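\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ph}{\varphi}
\newcommand{\tchi}{\tilde\chi}

\begin{document}
\title{Price's law in general asymptotically flat spacetimes:\\
a resonance alternative and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{Mos}, Moschidis derived polynomial decay for solutions of $\Box_g\ph=0$ on general radiating spacetimes from an integrated local energy decay estimate. The sharp late time asymptotics obtained since then require the metric to become stationary. This paper determines when sharp decay holds on asymptotically flat spacetimes of dimension $d+1\ge4$ with arbitrary bounded time dependence. We prove an alternative: either some bounded, spatially localised source drives an unbounded response, or all waves with compactly supported data obey Price's law. In particular, integrated local energy decay, and uniform local decay at any polynomial rate however slow, are both equivalent to uniform decay at the sharp rate. We also compute the leading term of the tail, in odd and even dimensions. On $3+1$ dimensional Bondi--Sachs spacetimes it is a multiple of $t^{-3}$, with coefficient given by the integral of the radiation field against a mass aspect. This coefficient is non-zero for generic data unless the Bondi mass vanishes.
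\end{abstract}

\tableofcontents

\section{Introduction}

The late time behaviour of solutions to the wave equation
\begin{equation}\label{wave}
\Box_g\ph=0
\end{equation}
on an asymptotically flat spacetime $(\M^{d+1},g)$, $d\ge3$, results from two mechanisms. In the near region, waves are delayed by trapping, reflected by obstacles or absorbed by horizons. In the far away region they radiate to null infinity, and a small part is scattered back. The $r^p$-weighted energy method of Dafermos and Rodnianski \cite{DR} separates the two: the near region enters only through an integrated local energy decay estimate (ILED). For a broad class of radiating spacetimes, with $\tau$ a hyperboloidal time function, it gives the following.

\begin{thm*}[Moschidis \cite{Mos}, informal statement]
An ILED with finite loss of derivatives implies $|\ph|\lesssim\tau^{-1+\epsilon}$. If, in addition, the horizon is non-degenerate and there are two asymptotically Killing vector fields with timelike span, then $|\ph|\lesssim\tau^{-d/2}$, up to an $\epsilon$ loss for even $d$.
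\end{thm*}

On a stationary black hole exterior with $d=3$, the true rate for compactly supported data is $\tau^{-3}$, as predicted by Price \cite{Pr}. This leads to two questions. Which asymptotically flat spacetimes obey Price's law? And what is the tail when the metric never settles down? Our answer is as follows.

\begin{thm*}
Let $(\M^{d+1},g)$, $d\ge3$, satisfy the bounded geometry, asymptotic flatness and well-posedness assumptions (G1)--(G3) below. These impose no decay on any time derivative of $g$. Then exactly one of the following holds.
\begin{description}
\item[1. Resonance.] There is a source $F$, supported in a bounded spatial region and bounded with all its derivatives, such that the forward solution of $\Box_g\ph=F$, or one of its derivatives, is unbounded in that region. There is then no ILED, and no uniform polynomial rate of local decay, whatever loss of derivatives is allowed.
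\item[2. Price's law.] Every solution of \eqref{wave} with compactly supported data decays at a rate determined by $d$ and the fall-off of $g$ alone. The rate is $\tau^{-3}$ for $d=3$ and Bondi fall-off, and $\tau^{-(d-1)}$ for even $d$ and sufficiently fast fall-off.
\end{description}
In the second case, the leading term of the tail is an explicit Minkowskian wave multiplied by a bounded solution of \eqref{wave}, provided that $g$ has a leading term at null infinity. See Theorems \ref{thm:alt} and \ref{thm:tail}.
\end{thm*}

\subsection{Comparison with earlier results}

On stationary spacetimes with $d=3$, Tataru \cite{Ta} deduced the upper bound $\tau^{-3}$ from local energy decay. The leading term was found by Angelopoulos--Aretakis--Gajic \cite{AAG} and Hintz \cite{H1}. For stationary spacetimes with even $d$, see \cite{H2,Pet}.

In the non-stationary case, Metcalfe--Tataru--Tohaneanu \cite{MTT} and Looi \cite{Lo} proved sharp upper bounds for $d=3$. They commute with the scaling vector field, which requires $\tau\partial_\tau g$ to be bounded in the near region. Oliver--Sterbenz \cite{OS} obtained weaker rates for more slowly settling metrics. The theory of Hintz \cite{H2,H3} concerns operators converging polynomially to a stationary model.

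The closest work is that of Luk and Oh \cite{LO}, who computed the leading term on dynamical spacetimes for odd $d$. They assume that the coefficients are ultimately stationary, that the limiting stationary operator is invertible, and that the solution obeys weak decay bounds. We owe to them the description of the tail as a Minkowskian wave generated near null infinity. They also treat quadratic null forms, and cancellations of the leading term, which we do not.

For time dependent perturbations that are compactly supported in space, there is a separate theory, based on Huygens' principle or on periodicity in time \cite{CS,Ki}. It goes back to Morawetz \cite{Mo}, who showed that in odd dimensions uniform local decay outside an obstacle improves itself to exponential decay.

In the present setting there is no stationary model, no scaling vector field, no periodicity and no Huygens principle. To our knowledge, the alternative, and the asymptotics on radiating spacetimes that do not settle down, are new in every dimension.

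\subsection{Statement of the main results}

\subsubsection{Assumptions on the spacetimes under consideration}

Set $\nu=\frac{d-1}2$. On $\R^{1+d}$ we write $\Box=-\partial_t^2+\Delta$ and
\[
r=|x|,\qquad \sigma=x/r,\qquad u=t-r,\qquad v=t+r,\qquad \tau=t-\jb r,
\]
where $\jb r=(1+r^2)^{1/2}$. In the coordinates $(\tau,x)$, let $Z$ denote any of the vector fields $\partial_\tau$, $\jb r\partial_{x^i}$. For $r\ge1$ these are equivalent to $\partial_u$, $r\partial_r$ and the rotations, in the coordinates $(u,r,\sigma)$.

Let $\M=\R_\tau\times\Sigma$, where the manifold $\Sigma$, possibly with boundary, is the union of a compact set and an end $\{|x|\ge R_0\}\subset\R^d$. We extend $x$ smoothly to $\Sigma$, with $|x|\le R_0$ off the end. This defines $r$ and $t$ on $\M$. We extend the family $Z$ to a finite, $\tau$-independent family spanning $T\M$.

We write $h=O(w)$ if $|Z^jh|\lesssim_j w$ for every $j\ge0$. By $\Diff^k$ we denote the operators $\sum_{j\le k}O(1)Z^j$. Fix $0<a_0\le a$ and define
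\begin{equation}\label{weights}
w_\beta=(\jb\tau+\jb r)^{-\nu}\jb\tau^{-\beta},\qquad
\omega_a=\jb r^{-2-a_0}\Big(\frac{\jb\tau}{\jb\tau+\jb r}\Big)^{a-a_0}.
\end{equation}
We consider an operator $P$, such as $\Box_g$ or a positive multiple of it, with the following properties.
\begin{description}
\item[(G1)] \emph{Bounded geometry.} $P\in\Diff^2$ has real coefficients.
\item[(G2)] \emph{Asymptotic flatness.} On the end, $P-\Box\in\omega_a\Diff^2$.
\item[(G3)] \emph{Well-posedness.} Each boundary component carries either the Dirichlet condition (an obstacle) or no condition (a horizon or a spacelike boundary). For each smooth $F$ supported in $\{\tau\ge0\}$, there is a unique smooth $\ph=GF$ supported in $\{\tau\ge0\}$ which solves $P\ph=F$ with these boundary conditions. If $F$ vanishes for $\tau\le s$, so does $GF$.
\end{description}
All sources will be smooth and supported in $\{\tau\ge0\}$. A Cauchy problem with smooth, compactly supported, compatible data reduces to a compactly supported source by a cut-off in time.

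\begin{rem*}
Assumption (G2) holds for $P=\Box_g$, with $a_0=a$, if $g$ has the asymptotics of \cite{Mos} with parameter $a\in(0,1]$ and the spheres have area element $r^{d-1}(1+O(r^{-1-a}))d\sigma$. The last condition is automatic in Bondi gauge. Without it a potential of size $r^{-2}$ may appear, and we do not treat that case.

Taking $a_0<a$ allows the coefficients at null infinity to grow like $u^{a-a_0}$. Moving obstacles are included by straightening the boundary.
\end{rem*}

The decay exponent will be $\nu+b(a)$, where
\begin{equation}\label{bdef}
b(a)=\begin{cases}
1+a,& d\text{ odd, or } d\text{ even and }a<\nu-1\quad\text{(Case I)},\\
\nu,& d\text{ even and }a>\nu-1\quad\text{(Case II)}.
\end{cases}
\end{equation}
For even $d$ we assume that $a,a_0\ne\nu-1$. This can be arranged by decreasing them slightly. We write $b=b(a)$.

\subsubsection{The resonance alternative}

\begin{thm}\label{thm:alt}
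Assume (G1)--(G3), and let $\K=\{r\le R\}$ with $R$ sufficiently large. The following statements about sources supported in $\K$ are equivalent, and do not depend on $R$.
\begin{enumerate}
\item \emph{(No resonance.)} If $F=O(1)$, then $GF=O(1)$ on $\K$.
\item \emph{(Integrated local energy decay.)} If $Z^jF\in L^2(\K)$ for all $j$, then $Z^jGF\in L^2(\K)$ for all $j$.
\item \emph{(Slow polynomial decay.)} There is an $\alpha>0$ with the following property. For every $m$ there are $m'$ and $C$ such that, for all $s\ge0$ and all $F$ supported in $\{|\tau-s|\le1\}$,
\begin{equation}\label{weak}
|Z^{\le m}GF|\le C\jb{\tau-s}^{-\alpha}\sup|Z^{\le m'}F|\qquad\text{on }\K.
\end{equation}
\item \emph{(Sharp decay.)} Estimate \eqref{weak} holds with $\alpha=\nu+b(a_0)$.
\end{enumerate}
\end{thm}

We call $P$ \emph{non-resonant} if these statements hold.

\begin{rem*}
The first statement involves neither decay nor an estimate. It is the analogue of Perron's criterion \cite{Pe} for the exponential stability of ordinary differential equations. In the third statement, polynomial decay cannot be weakened to logarithmic decay: on static spacetimes with stable trapping, the latter holds \cite{Mos2} while ILED fails \cite{Ra}.
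\end{rem*}

\subsubsection{The leading term of the tail}

To compute the tail in Case I, we need $P-\Box$ to have a leading term.
\begin{description}
\item[(G4)] For some $N,\eta>0$, and a second order operator $V_1(u,\sigma;\partial_u,r\partial_r,\partial_\sigma)$ with coefficients independent of $r$, we have on the end
\[
P-\Box-r^{-2-a}V_1\in\jb\tau^Nr^{-2-a-\eta}\Diff^2 .
\]
\end{description}

\begin{thm}\label{thm:tail}
Let $P$ satisfy (G1)--(G3) and be non-resonant. Let $\ph=GF$ with $F$ compactly supported. Then
\begin{equation}\label{upper}
\ph=O(w_b),
\end{equation}
and the radiation field $\Phi(u,\sigma)=\lim_{r\to\infty}r^\nu\ph$ exists.

In Case I, assume also (G4). Then there are $\delta>0$ and a solution $\zeta=1+O(\jb r^{-\delta})$ of $P\zeta=0$ on $\{\tau\ge2\}$, both independent of $F$, such that
\begin{equation}\label{asym}
\ph=\zeta\,\T+O(w_{b+\delta})\qquad\text{for }\tau\ge2 .
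\end{equation}
The function $\T$ is given as follows.
\begin{enumerate}
\item In Case I, with $A(\sigma)=\int_\R V_1(u,\sigma;\partial_u,-\nu,\partial_\sigma)\Phi\,du$,
\begin{equation}\label{TI}
\T=\T_b[A]:=\frac{c_b}{2\pi^\nu}\,(t^2-r^2)^{-b}\int_{\Sp^{d-1}}\big(2(t-x\cdot\sigma')\big)^{b-\nu}A(\sigma')\,d\sigma' .
\end{equation}
Here $c_b=\prod_{j=1}^{\nu-1}(j-b)$ for odd $d$, and $c_b=\Gamma(\nu-b)/\Gamma(1-b)$ for even $d$.
\item In Case II, with $\chi(r)$ a cut-off supported in the end and equal to $1$ for large $r$,
\begin{equation}\label{TII}
\T=q\,\mathcal E,\qquad \mathcal E=-\frac{(t^2-r^2)^{-\nu}}{2\pi^\nu\,\Gamma(1-\nu)},\qquad q=\int\Box(\chi\ph)\,dtdx .
\end{equation}
The continuous linear functional $F\mapsto q$ is not identically zero.
\end{enumerate}
If $P1=0$ and there is no Dirichlet boundary, one can take $\zeta=1$.
\end{thm}

\begin{rem*}
The profile $\zeta$ replaces the zero energy state of the stationary theory. If it keeps oscillating, then \eqref{asym} shows that $\partial_\tau\ph$ decays no faster than $\ph$. The constant $c_b$ vanishes exactly when $a$ is an integer smaller than $\nu-1$. When $\T=0$, we obtain faster decay but do not identify its rate.
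\end{rem*}

\subsection{Applications}

\subsubsection{Price's law on radiating $3+1$ dimensional spacetimes}

Let $d=3$, and let $\gamma$ be the round metric on $\Sp^2$, with connection $\nabla$. Suppose that on the end $g$ has the Bondi--Sachs form
\[
g=-e^{2\lambda}(Y\,du^2+2\,du\,dr)+r^2h_{AB}(d\sigma^A-U^Adu)(d\sigma^B-U^Bdu),\qquad\det h=\det\gamma .
\]
Assume that $Y-1$, $rU$, $h-\gamma$ and $\lambda$ are $O(r^2\omega_1)$. Assume also that, up to errors $O(\jb\tau^Nr^{-1-\eta})$,
\begin{equation}\label{bondi}
Y=1-\frac{2M(u,\sigma)}r,\qquad h=\gamma+\frac{C(u,\sigma)}r,\qquad rU^A=-\frac{\nabla_BC^{AB}}{2r},\qquad\lambda=0 .
\end{equation}
These are the usual leading terms for a vacuum metric \cite{MW}. No limit is required as $u\to\infty$, and the shear $C$ may be unbounded. Set
\[
\mathfrak m=M-\tfrac14\nabla_A\nabla_BC^{AB}.
\]
Its spherical mean is the Bondi mass, and in vacuum $\partial_u\mathfrak m=-\frac18|\partial_uC|^2$.

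\begin{cor}\label{cor:bondi}
Extend $\lambda$ to an $O(1)$ function on $\M$. Suppose that $P=e^{2\lambda}\Box_g$ satisfies (G1) and (G3) and is non-resonant. Then for compactly supported $F$ and $\tau\ge2$,
\begin{equation}\label{price}
GF=-\frac{2\,\zeta}{\pi\,(t^2-r^2)^2}\int_\R\int_{\Sp^2}\mathfrak m(u',\sigma')\,\Phi(u',\sigma')\,(t-x\cdot\sigma')\,d\sigma'du'+O(w_{2+\delta}).
\end{equation}
In particular, for bounded $r$,
\[
GF=-\frac2\pi\,\zeta\,\tau^{-3}\iint\mathfrak m\,\Phi\,d\sigma du+O(\tau^{-3-\delta}).
\]
If the Bondi mass is non-zero for some $u>2$, then $\iint\mathfrak m\Phi\neq0$ for all $F$ outside a closed hyperplane.
\end{cor}

On subextremal Kerr, where ILED was proved in \cite{DRS}, this recovers the known $\tau^{-3}$ tail.

\subsubsection{Radiating small perturbations of Minkowski spacetime}

\begin{cor}\label{cor:small}
There is an $\epsilon_0=\epsilon_0(d)>0$ with the following property. Let $V\in\omega_a\Diff^2$ on $\R^{1+d}$ be real, and suppose that the coefficients of $\jb r^2V$ and their first $Z$-derivatives are bounded by $\epsilon_0$. Then $\Box+V$ satisfies (G1)--(G3) and is non-resonant.
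\end{cor}

Thus Theorem \ref{thm:tail} is unconditional on these backgrounds. The corresponding result of \cite{Mos} gives the rate $\tau^{-d/2+O(\epsilon_0)}$ and requires higher time derivatives of the metric to decay.

\subsubsection{Nonlinear equations: convergence implies a rate}

\begin{cor}\label{cor:nl}
Let $P$ satisfy (G1)--(G3) and be non-resonant. Let $\mathcal N(p,y)$, $p\in\M$, vanish to second order at $y=0$, with all its $y$-derivatives $O(1)$ locally uniformly in $y$. Let $\ph$ be supported in $\{\tau\ge0\}$, satisfy the boundary conditions, and solve
\[
P\ph=F+\jb r^{-\nu-2-a}\,\mathcal N\big(p,\jb r^\nu Z^{\le2}\ph\big)
\]
with $F$ compactly supported. If $\ph=O(\jb r^{-\nu})$, and $\jb r^\nu\ph\to0$ uniformly as $\tau\to\infty$, then $\ph=O(w_b)$.
\end{cor}

The solution may be large and the equation quasilinear. For $d=3$ and $a=1$, admissible nonlinearities include $\ph^4$ and $\ph\,g(d\ph,d\ph)$, but not quadratic null forms.

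\subsection{Outline of the paper and technical comments}

To turn a bound into decay, one would like to apply it to $\theta\ph$, where $\theta$ switches on slowly around a time $T$. The commutator $[P,\theta]\ph$ gains a factor $T^{-1}$, but decays too slowly in $r$. We cancel its far away part exactly by adding a solution $z$ of a reference equation (Lemma \ref{lem:cut}). The correction $z$ is the commutator of $\theta$ with the reference solution operator. It is therefore small, apart from the tail of the radiation emitted before time $T$.

In Section \ref{sec:flat} we estimate the flat solution operator by integrating along outgoing rays. This uses no regularity under $u\partial_u$, and works in all dimensions. Section \ref{sec:cut} shows that any time-integrable decay of $G$ improves itself to the sharp rate. Section \ref{sec:far} proves such decay for small radiating perturbations of $\Box$, starting from an estimate of $r^p$ type with $p=1$. In Section \ref{sec:alt} these perturbations serve as the reference equation, and we prove Theorem \ref{thm:alt}. Sections \ref{sec:tail} and \ref{sec:app} contain the proofs of Theorem \ref{thm:tail} and of the corollaries.

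Each step loses derivatives. For this reason we never sum a Neumann series: every iteration gains a power of $\tau$ and stops after finitely many steps.

\section{Notational conventions}

\subsection{Conventions on estimates}
An implication ``if $F=O(w)$, then $\ph=O(w')$'' for a linear map means that for every $m$ there are $m'$ and $C$ with
\[
\sup|Z^{\le m}\ph|/w'\le C\sup|Z^{\le m'}F|/w .
\]
The constants are always independent of the time parameters $n,s,T,L$. The number $\delta\in(0,1)$ may decrease from line to line, and is independent of $m$.

Decreasing $a_0$ weakens (G2). We will therefore assume that $a_0<\frac12$, except in statement 4 of Theorem \ref{thm:alt}.

We will use two elementary facts.
\begin{itemize}
\item The convolution of $\jb n^{-1-\delta}$ with itself is $\lesssim\jb n^{-1-\delta}$.
\item If $h=O(w)$ and $|h|\lesssim\epsilon w$ with $\epsilon\le1$, then $h=O(\epsilon^\kappa w)$ for each $\kappa\in(0,1)$.
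\end{itemize}
The second follows by interpolation on products of unit time intervals and dyadic annuli, on which all our weights are essentially constant.

\subsection{Slabs and cut-offs}
Let $S_n=\{|\tau-n|\le1\}$. Using a fixed, translation invariant partition of unity in $\tau$, we write $f=\sum_{n\in\mathbb Z}f_n$ with $f_n$ supported in $S_n$. By causality, $Gf=\sum Gf_n$ is a locally finite sum.

Fix a smooth $\vartheta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a large $R_1$, to be chosen in Section \ref{sec:alt}, put
\[
\tchi=\vartheta(r/2R_1),\qquad\chi=\vartheta(r/4R_1).
\]
Thus $\tchi=1$ on the support of $\chi$. When $\M=\R^{1+d}$, we may instead take $\chi=\tchi=1$. Finally, let
\[
m_T=\big(T/(T+\jb r)\big)^\nu,
\]
so that $w_\beta\sim T^{-\nu-\beta}m_T$ for $\tau\sim T$.

\section{Estimates on Minkowski spacetime}\label{sec:flat}

Let $G_0$ be the forward solution operator of $\Box$, and let $\chi_+^z(y)=y_+^z/\Gamma(z+1)$. Recall that $G_0$ is convolution with
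\[
-\tfrac12\pi^{-\nu}\chi_+^{-\nu}(t^2-r^2)
\]
on the forward cone, defined by analytic continuation in the exponent \cite{Ri}, \cite[\S6.2]{Ho}.

\subsection{Integration along outgoing rays}

Fix $(t,x)$ with $x\ne0$, and write the source point as $(t',x')=(u'+r',r'\sigma')$. Then
\[
(t-t')^2-|x-x'|^2=2\ell(\varrho-r'),
\]
where
\[
\ell=u-u'+r(1-\sigma\cdot\sigma'),\qquad\varrho=\frac{(u-u')(v-u')}{2\ell}.
\]
The past of $(t,x)$ is $\{u'<u,\ r'<\varrho\}$, and $u-u'\le2\varrho\le v-u'$. Integrating first in $r'$, we obtain
\begin{equation}\label{rep}
G_0F(t,x)=-\frac1{2\pi^\nu}\int_{-\infty}^u\int_{\Sp^{d-1}}(2\ell)^{-\nu}JF(u',\varrho,\sigma')\,d\sigma'du',\qquad
JF=\chi_+^{-\nu}*_r\big(r_+^{d-1}F\big).
\end{equation}
Indeed, the corresponding identity with exponent $z$ in place of $-\nu$ is Fubini's theorem for $\operatorname{Re}z>0$, and both sides are analytic for $\operatorname{Re}z>-\nu-1$.

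\begin{prop}\label{prop:flat}
Let $p>0$, with $p\neq\nu$ if $d$ is even. Put $p_*=p$ for odd $d$ and $p_*=\min(p,\nu)$ for even $d$. If $F=O(\jb r^{-\nu-1-p})$ is supported in $\{|u|\le2\}$, then
\begin{equation}\label{flat}
G_0F=O(w_{p_*}).
\end{equation}
Moreover, the following hold for $u\ge6$.
\begin{enumerate}
\item If $p_*=p$ and $F=r^{-\nu-1-p}F_0(u,\sigma)+O(r^{-\nu-1-p-\eta})$ for $r\ge1$, then
$\big|G_0F+\T_p[\int F_0\,du]\big|\lesssim w_{p+\delta}$.
\item If $p_*<p$, then $\big|G_0F-\mathcal E\int F\,dtdx\big|\lesssim w_{\nu+\delta}$.
\end{enumerate}
\end{prop}

\begin{proof}
We have
\[
JF(r)=r^{\nu+1}\big\langle\chi_+^{-\nu}(1-y),\,y_+^{d-1}F(ry)\big\rangle .
\]
The distribution has finite order near $y=1$. On $[0,1)$ it equals $(1-y)^{-\nu}/\Gamma(1-\nu)$, which vanishes for odd $d$. The part near $y=1$ is thus bounded by $r^{\nu+1}\jb r^{-\nu-1-p}$. The rest, present only for even $d$, is bounded by $r^{-\nu}\int_0^ry^{2\nu}\jb y^{-\nu-1-p}dy$. Since $r\partial_rJ=J(r\partial_r+\nu+1)$, it follows that
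\begin{equation}\label{Jbound}
|(r\partial_r)^jJF|\lesssim r^{\nu+1}\jb r^{-\nu-1-p_*}.
\end{equation}

Next, $\frac12(1-\sigma\cdot\sigma')(v-u')\le\ell\le v-u'$. For $k>0$ the function $(1-\sigma\cdot\sigma')^{k-\nu}$ is integrable on the sphere. Hence
\begin{equation}\label{ang}
\int_{\Sp^{d-1}}\ell^{-\nu}\varrho^{-k}\,d\sigma'\lesssim(v-u')^{-\nu}(u-u')^{-k},\qquad k>0 .
\end{equation}
Insert \eqref{Jbound} and \eqref{ang} in \eqref{rep}. For $u\ge3$ take $k=p_*$. For $u\le3$ and $r\ge1$ take $k=\min(p_*,\frac12)$. In the remaining compact region, use the local energy estimate. This gives $|G_0F|\lesssim w_{p_*}$.

Translations and rotations commute with $G_0$. At fixed $u$ and $\sigma$, all $r\partial_r$-derivatives of positive order of $\log\ell$ and $\log\varrho$ are bounded. So $(r\partial_r)^j$ may be applied under the integral in \eqref{rep} without changing the estimate. This proves \eqref{flat}.

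In the situation of Part 1, the identity $\chi_+^z*\chi_+^{z'}=\chi_+^{z+z'+1}$ (for odd $d$, direct differentiation) gives
\[
JF=c_pr^{-p}F_0+O(r^{-p-\delta})\qquad\text{for }r\ge2.
\]
In the situation of Part 2, replacing $(1-y)^{-\nu}$ by $1+O(y)$ away from $y=1$ gives
\[
JF=\Gamma(1-\nu)^{-1}r^{-\nu}\int_0^\infty y^{d-1}F\,dy+O(r^{-\nu-\delta}).
\]
The remainders are handled by \eqref{ang}. In the main terms, setting $u'=0$ in $\ell$ and $\varrho$ causes a relative error $O(u^{-1})$, and produces \eqref{TI} and \eqref{TII}.
\end{proof}

\subsection{Summable solution operators}

\begin{defn}
A forward solution operator $G$ is \emph{summable} if, whenever $0\le c'<c$ and $c'\le\nu$, there is a $\delta>0$ such that
\begin{equation}\label{summ}
F=O(\jb r^{-2-c}),\quad\operatorname{supp}F\subset S_n\quad\Longrightarrow\quad GF=O\big(\jb r^{-c'}\jb{\tau-n}^{-1-\delta}\big).
\end{equation}
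\end{defn}

\begin{lem}\label{lem:G0}
$G_0$ is summable.
\end{lem}

\begin{proof}
We may assume $n=0$ and $c=c'+\delta$ with $\delta\le\frac14$. The solution near a point with coordinate $v$ depends only on the part of $F$ in $\{r\lesssim\jb v\}$. After a smooth cut-off to this region, $F=O(\jb v^{\nu-c'}\jb r^{-\nu-2-\delta})$. Apply \eqref{flat} with $p=1+\delta$.
\end{proof}

We record one consequence of \eqref{summ}. Use the pairs $(c,c')=(a_0,\frac{a_0}2)$ and $(\nu+\frac{a_0}2,\nu)$, together with $m_T\le\min\{1,(T/\jb r)^{\nu-a_0/2}\}$. For summable $G$ and $F$ supported in $S_n$, this gives
\begin{equation}\label{summT}
F=O(\jb r^{-2-a_0}m_T)\quad\Longrightarrow\quad GF=O\big(\min(\jb r,T)^{-a_0/2}\,m_T\,\jb{\tau-n}^{-1-\delta}\big).
\end{equation}

\section{From summability to the sharp upper bound}\label{sec:cut}

In this section $P$ satisfies (G1)--(G3).

\subsection{Cutting off in time}

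\begin{lem}\label{lem:cut}
Let $P_*$ be an operator on $\R^{1+d}$ satisfying (G3), with solution operator $G_*$. Let $\ph=GF$, let $\theta$ be a smooth function of $\tau$, and set
\[
f=P_*(\chi\ph),\qquad z=[G_*,\theta]f,\qquad E=P\tchi-\tchi P_* .
\]
Then
\begin{equation}\label{cut}
\theta\ph=-\tchi z+G\Big(Ez+\theta F+[P,\theta](1-\chi)\ph+[P-P_*,\theta]\chi\ph\Big).
\end{equation}
Moreover,
\begin{equation}\label{res}
GF=\tchi G_*(\chi F)+G\big((1-\chi)F-EG_*(\chi F)\big).
\end{equation}
\end{lem}

\begin{proof}
Since $G_*f=\chi\ph$, we have $P_*z=-[P_*,\theta]\chi\ph$. Therefore
\[
P(\theta\ph+\tchi z)=\theta F+[P,\theta]\ph-[P_*,\theta]\chi\ph+Ez .
\]
The function $\theta\ph+\tchi z$ satisfies the boundary conditions, so \eqref{cut} follows from uniqueness. Likewise, \eqref{res} follows from $P\tchi G_*(\chi F)=\chi F+EG_*(\chi F)$.
\end{proof}

Suppose that $0\le\theta\le1$ and that all derivatives of $\theta$ are $O(L^{-1})$. We can write
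\begin{equation}\label{comm}
[G_*,\theta]f_n=G_*\big((\theta-\theta(n))f_n\big)-(\theta-\theta(n))G_*f_n .
\end{equation}
Thus $[G_*,\theta]f_n$ obeys the estimates available for $G_*f_n$, with the extra factor $\min(1,\jb{\tau-n}/L)$.

For $P_*=\Box$, assumption (G2) gives $E\in\omega_a\Diff^2\subset\jb r^{-2-a_0}\Diff^2$.

\begin{lem}\label{lem:pair}
If \eqref{summ} holds for $(c,c')=(\nu+a_0,\nu)$, then $G$ is summable.
\end{lem}

\begin{proof}
Given $(c,c')$, put $c''=\min\{\nu,\max(c',c-\frac{a_0}2)\}$ and use \eqref{res} with $G_*=G_0$. By Lemma \ref{lem:G0}, the first term is $O(\jb r^{-c''}\jb{\tau-n}^{-1-\delta})$. The new source is $O(\jb r^{-2-c''-a_0}\jb{\tau-n}^{-1-\delta})$. Decompose it into slabs and repeat. Each step increases $c$ by at least $a_0/2$ or replaces it by $\nu+a_0$, and in the latter case the hypothesis applies.
\end{proof}

\subsection{The sharp upper bound}

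\begin{prop}\label{prop:sharp}
Let $G$ be summable and $\beta\le b$. If $F=O(\omega_aw_\beta)$, then $\ph=GF=O(w_\beta)$.
\end{prop}

\begin{proof}
Summability gives $\ph=O(\jb\tau^{|\beta|}\jb r^{-\nu})$, so $\ph=O(w_{\beta'})$ with $\beta'=-\nu-|\beta|$. It suffices to improve any such exponent $\beta'\le\beta$ to $\min(\beta'+\delta,\beta)$, with $\delta$ independent of $\beta'$.

Let $T\ge4$, and apply Lemma \ref{lem:cut} with $P_*=\Box$ and $\theta=\vartheta(\tau/T)$. All terms in \eqref{cut} vanish for $\tau\le T$. By causality we only need to estimate the sources for $\tau\le5T$. Notice that $f=O(\omega_aw_{\beta'})$.

\emph{Late slabs.} For $T/2\le n\le6T$ we have $f_n=O(T^{-\nu-\beta'}\jb r^{-2-a_0}m_T)$. By \eqref{summT} and \eqref{comm},
\[
[G_0,\theta]f_n=O\big(T^{-\nu-\beta'-1}m_T\jb{\tau-n}^{-\delta}\big).
\]
For $n<T/2$ we have $\theta f_n=0$. Summing over $n$ therefore gives
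\begin{equation}\label{zsplit}
z=-\theta\sum_{n<T/2}G_0f_n+O(T^{-\nu-\beta'-\delta}m_T).
\end{equation}

\emph{Early slabs.} In Case I let $p=b$. In Case II let $p=\min(1+a,\nu+\frac{a_0}4)$. In both cases $p_*=b$ and $p\le1+a$. From \eqref{weights},
\[
f_n=O\big(\jb n^{p-1-a_0-\beta'}\jb r^{-\nu-1-p}\big).
\]
Proposition \ref{prop:flat} now gives, for $n<T/2$ and $T\le\tau\le5T$,
\begin{equation}\label{early}
G_0f_n=O\big(\jb n^{b-\beta'-1-3a_0/4}\,T^{-\nu-b}m_T\big).
\end{equation}
The sum of the powers of $\jb n$ is $\lesssim1+T^{b-\beta'-a_0/2}$. Hence
\[
z=O\big((T^{-\nu-b}+T^{-\nu-\beta'-\delta})m_T\big).
\]

\emph{Conclusion.} The two commutator terms in \eqref{cut} are $O(T^{-\nu-\beta'-1}\jb r^{-2-a_0}m_T)$. Also, $\theta F=O(T^{-\nu-\beta}\jb r^{-2-a_0}m_T)$. Applying \eqref{summT} to $G$, we obtain
\[
\ph=O\big((T^{-\nu-\beta}+T^{-\nu-\beta'-\delta})m_T\big)\qquad\text{for }2T\le\tau\le4T .
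\]
This is the required improvement.
\end{proof}

\section{Radiating small perturbations of Minkowski spacetime}\label{sec:far}

In this section $P=\Box+V$ is as in Corollary \ref{cor:small}. Only the bound $V\in\jb r^{-2-a_0}\Diff^2$ and the smallness condition are used, so all estimates are invariant under time translation. We use the coordinates $(\tau,x)$, in which
\begin{equation}\label{boxhyp}
\Box=\Delta_x-\jb r^{-2}\partial_\tau^2-2B\partial_\tau,\qquad B=\jb r^{-1}\big(x\cdot\nabla+\nu+\tfrac12\jb r^{-2}\big).
\end{equation}
The operator $B$ is formally skew-adjoint.

Let $\xi=(\xi_0,\xi')$ be the symbols of $\partial_\tau$ and $\jb r\nabla$. The quadratic form associated with $\jb r^2P$ is
\begin{equation}\label{symbol}
|\xi'|^2-\xi_0^2-2(x\cdot\xi')\xi_0+O(\epsilon_0)|\xi|^2 .
\end{equation}
Its flat part has eigenvalues $\pm\jb r$ and $1$, so the form is Lorentzian. It is negative at $\xi=(1,\kappa x)$ for $0\le\kappa\le1$. Thus $\tau$ and $t$ are time functions, and the past of any point meets $\{\tau\ge s\}$ in a compact set. This gives (G3).

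\subsection{An $r$-weighted energy estimate at all orders}

We will use, both as a multiplier and as a commutator, the vector field
\[
X=x\cdot\nabla+\jb r^{-1}\partial_\tau .
\]
For large $r$ it is essentially the multiplier $r\partial_r$ of \cite{DR}. The favourable sign on commutation parallels the one exploited in \cite{Sc,Mos}. In Cartesian coordinates $X=x\cdot\nabla+\jb r\partial_t$, from which one computes
\begin{equation}\label{XQ}
[\Box,X]=\Box+Q,\qquad Q=\Delta_x+\jb r^{-2}\partial_\tau^2 .
\end{equation}
Below, norms and inner products are those of $L^2(\R^{1+d})$. We set
\[
N_m(\psi)=\|\jb r^{-1}Z^{\le m+1}\psi\|.
\]

\begin{prop}\label{prop:energy}
For every $m\ge0$ we have $N_m(GF)\lesssim_m\|\jb rZ^{\le m}F\|$.
\end{prop}

\begin{rem*}
The smallness constant $\epsilon_0$ does not depend on $m$.
\end{rem*}

\begin{proof}
We may assume that $F$ is real. We may also cut off $V$ and $F$ to $\{|\tau|+\jb r\lesssim R'\}$, prove the estimate uniformly in $R'$, and let $R'\to\infty$, using finite speed of propagation. After this cut-off, $\ph=GF$ is $G_0$ of a compactly supported function. So $\ph=O(w_\nu)$ by Proposition \ref{prop:flat}, and all the norms below are finite.

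\emph{The case $m=0$.} Let $\psi=O(w_\nu)$ with $\Box\psi=O(\jb r^{-2}w_\nu)$. Integration by parts gives
\begin{equation}\label{ident}
-2\big(\Box\psi,(X+\nu)\psi\big)=\|\nabla\psi\|^2+\|\jb r^{-1}\partial_\tau\psi\|^2 .
\end{equation}
Formally, this follows from \eqref{XQ} and $X^*=-X-d$. To justify it, integrate over $\{r\le\rho\}$ using \eqref{boxhyp}. The only borderline term, $\jb r B\partial_\tau\psi\cdot B\psi$, is a total $\tau$-derivative. All boundary terms are $O(\rho^{-1})$.

By Hardy's inequality, the right hand side of \eqref{ident} is comparable to $N_0(\psi)^2$. Since $X\in\Diff^1$, the usual integration by parts bounds $|(V\psi,(X+\nu)\psi)|$ by $C\epsilon_0N_0(\psi)^2$. Thus
\begin{equation}\label{basic}
N_0(\psi)^2\lesssim-\big(P\psi,(X+\nu)\psi\big),
\end{equation}
which proves the case $m=0$.

\emph{Commutation.} Let $m\ge1$, and write
\[
N_m=N_m(\ph),\qquad D=N_{m-1}(\ph)+\|\jb rZ^{\le m}F\|.
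\]
We will show that $N_m\lesssim D$.

Let $K$ denote any translation or rotation of Minkowski spacetime. These commute with $\Box$, and together with $X$ they span the fields $Z$ with $O(1)$ coefficients. It therefore suffices to estimate $N_0(\psi)$ for $\psi=X^jK^i\ph$, $i+j=m$.

By \eqref{XQ}, $PX=(X+1)P+Q'$ with $Q'=Q+[V,X]-V$. The principal part of $\jb r^2Q'$ is $\sum Z^2$ up to $O(\epsilon_0)$, and is thus positive definite. Iterating this relation,
\[
P\psi=(X+1)^jK^iF+jQ'X^{j-1}K^i\ph+(X+1)^j[V,K^i]\ph+\jb r^{-2}\Diff^m\ph .
\]
The second term has a good sign in \eqref{basic}. Indeed, moving $X$ across the inner product,
\[
-\big(Q'X^{j-1}K^i\ph,(X+\nu)\psi\big)\le(Q'\psi,\psi)+CN_mD\le C'N_mD .
\]
Consequently,
\begin{equation}\label{top}
N_0(X^m\ph)^2\lesssim N_mD,\qquad
N_m^2\lesssim N_mD+N_m\|\jb r^{-1-a_0}Z^{\le m+1}\ph\| .
\end{equation}

\emph{The bounded region.} The symbol of $X$ vanishes when $\xi_0=-x\cdot\xi'$. There \eqref{symbol} equals $(1+O(\epsilon_0))|\xi|^2$. So $P$ and $X$ have no common characteristic. Interior elliptic estimates on unit time intervals, and the first bound in \eqref{top}, give
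\[
\|\ph\|_{H^{m+1}(r\le\rho)}\lesssim_\rho N_0(X^m\ph)+D\lesssim(N_mD)^{1/2}+D .
\]
The part $r\ge\rho$ of the last norm in \eqref{top} is at most $\rho^{-a_0}N_m$. Choosing $\rho$ large in terms of $m$, we obtain $N_m\lesssim D$.
\end{proof}

\subsection{From integrated decay to summability}

\begin{prop}\label{prop:far}
$G$ is summable. Moreover, if $F=O(1)$ is supported in $S_n\cap\{r\le\rho\}$ for a fixed $\rho$, then
\begin{equation}\label{farloc}
GF=O(\jb{\tau-n}^{-\mu}),\qquad\mu=\nu+1+a_0>2 .
\end{equation}
\end{prop}

The proof adapts Sj\"ostrand's localisation argument \cite{Sj} for the off-diagonal decay of inverses (see also \cite{Ja}). Because derivatives are lost, the scale of localisation must grow with time.

\begin{proof}
Define
\[
|\ph|_{m,n}=\sup_{S_n}\jb r^\nu|Z^{\le m}\ph|,\qquad |F|'_{m,n}=\sup_{S_n}\jb r^{2+\nu+a_0}|Z^{\le m}F| .
\]
We first claim that
\begin{equation}\label{l2}
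\big\||GF|_{m,n}\big\|_{\ell^2_n}\lesssim\big\||F|'_{m',n}\big\|_{\ell^2_n}.
\end{equation}
Proposition \ref{prop:energy} and the Sobolev inequality give this with the weight $\jb r^{\nu-1/2}$ in place of $\jb r^\nu$ on the left. Now use $GF=G_0(F-VGF)$, Lemma \ref{lem:G0} and Young's inequality. Each application raises the exponent by $a_0/2$, until it reaches $\nu$.

Next, let $F=O(\jb r^{-2-\nu-a_0})$ be supported in a slab, which we translate to $S_0$, and let $\ph=GF$. For $L\ge1$ and $j\in\mathbb Z$, set
\[
y_m(j)=\Big(\sum_{|n-jL|\le L}|\ph|_{m,n}^2\Big)^{1/2}.
\]
By \eqref{l2}, $y_m(j)\lesssim1$.

Let $\theta$ be a bump function on the scale $L$, equal to $1$ for $|\tau-jL|\le2L$ and supported in $|\tau-jL|\le3L$. With $\chi=\tchi=1$, formula \eqref{cut} reads
\[
\theta\ph=-z+G\big(Vz+\theta F+[V,\theta]\ph\big),\qquad z=[G_0,\theta]f,\qquad f=F-V\ph .
\]
By \eqref{comm}, the contribution of $f_n$ to $|z|_{m,n'}$ is at most
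\[
C\jb{n'-n}^{-1-\delta}\min(1,\jb{n'-n}/L)\,|f|'_{m',n}.
\]
It vanishes unless $n$ or $n'$ lies within $4L$ of $jL$. By Schur's test, the slabs with $|n-iL|\le L$ therefore contribute to the $\ell^2$ norm of $z$ with a factor $\lesssim L^{-\delta}\jb{i-j}^{-1-\delta}$. The term $[V,\theta]\ph$ carries a factor $L^{-1}$. Thus \eqref{l2} gives
\[
y_m(j)\lesssim\jb j^{-1-\delta}+L^{-\delta}\sum_i\jb{j-i}^{-1-\delta}y_{m'}(i).
\]
After $k$ iterations,
\[
y_m(j)\lesssim_k\jb j^{-1-\delta}+L^{-k\delta}.
\]

Given $n\ge1$, take $L=n^{\delta/4}$, $j=\lfloor n/L\rfloor$ and $k\ge8\delta^{-2}$. We obtain $|\ph|_{m,n}\lesssim n^{-1-\delta/2}$. By Lemma \ref{lem:pair}, $G$ is summable. Estimate \eqref{farloc} is Proposition \ref{prop:sharp} with $a=a_0$, applied to the time translates of $P$.
\end{proof}

Summing \eqref{farloc} over $n$ proves Corollary \ref{cor:small}.

\section{Proof of Theorem \ref{thm:alt}}\label{sec:alt}

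Fix $R_1\ge R_0$ so large that Section \ref{sec:far} applies to
\[
P_\infty=\Box+\vartheta(r/R_1)(P-\Box)\qquad\text{on }\R^{1+d}.
\]
Let $G_\infty$ be its solution operator, and let $R\ge9R_1$.

We use Lemma \ref{lem:cut} with $P_*=P_\infty$. Since $P=P_\infty$ on the support of $\tchi$, it gives, whenever $\theta F=0$,
\begin{equation}\label{cut2}
\theta\ph=-\tchi z+G\big([P,\tchi]z+[P,\theta](1-\chi)\ph\big),\qquad z=[G_\infty,\theta]f,
\end{equation}
where $f=\chi F+[P,\chi]\ph$. If $F$ is supported in $\K$, so are $f$ and the argument of $G$.

In Steps 1 and 2, $F=O(1)$ is supported in $\K\cap S_s$, $\ph=GF$, and all estimates are on $\K$.

\medskip\noindent\emph{Step 1: each of statements 1 and 2 implies statement 3.}
By uniqueness and the closed graph theorem, $G$ is continuous for the $C^\infty_{\rm loc}$ topology. A second application of the closed graph theorem, with the Sobolev inequality, turns statements 1 and 2 into the estimates
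\begin{equation}\label{lp}
\Big\|\sup_{\K\cap S_n}|Z^{\le m}GH|\Big\|_{\ell^p_n}\lesssim\Big\|\sup_{S_n}|Z^{\le m'}H|\Big\|_{\ell^p_n}
\end{equation}
for sources $H$ supported in $\K$, with $p=\infty$ and $p=2$ respectively. In particular, these norms of $\ph$ and $f$ are bounded uniformly in $s$.

Take $\theta=\vartheta((\tau-s)/T)$ with $T\ge2$. By \eqref{comm} and \eqref{farloc}, the $\ell^p$ norms of $z$ are bounded by
\[
CT^{-1}\sum_n\jb n^{1-\mu}\lesssim T^{-1}.
\]
Then \eqref{cut2} and \eqref{lp} give the same bound for $\theta\ph$. Hence \eqref{weak} holds with $\alpha=1$.

\medskip\noindent\emph{Step 2: if \eqref{weak} holds for some $\alpha\in(0,1)$, it holds for $2\alpha$.}
We now cut off on a unit time scale. Let $T\ge4$ and $\theta=\vartheta(\tau-s-T)$. By hypothesis, $f=O(\jb{\tau-s}^{-\alpha})$.

By causality, $z$ vanishes for $\tau\le s+T$, and the slabs of $f$ later than $s+T+3$ do not contribute to it. For $T\le\tau-s\le3T$, estimate \eqref{farloc} therefore gives
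\[
z=O\Big(\sum_{0\le k\le T+4}\jb{\tau-s-k}^{-\mu}\jb k^{-\alpha}\Big)=O\big(T^{-\alpha}\jb{\tau-s-T}^{1-\mu}\big).
\]
The term $[P,\theta](1-\chi)\ph$ obeys the same bound.

Apply \eqref{weak} a second time, now to the source in \eqref{cut2}. At $\tau=s+2T$ we obtain
\[
|Z^{\le m}\ph|\lesssim T^{-\alpha+1-\mu}+T^{-\alpha}\sum_{0\le k\le T+2}\jb{T-k}^{-\alpha}\jb k^{1-\mu}\lesssim T^{-2\alpha},
\]
because $\mu>2$.

\medskip\noindent\emph{Step 3: statement 3 implies that $G$ is summable.}
After finitely many applications of Step 2, decreasing $\alpha$ slightly if it equals $1$, we have \eqref{weak} for some $\alpha>1$.

Let $F=O(\jb r^{-2-\nu-a_0})$ be supported in $S_n$, and use \eqref{res} with $G_*=G_\infty$. By Proposition \ref{prop:far}, the argument of $G$ is $O(\jb{\tau-n}^{-1-\delta})$, and it is supported in $\K$. Hence $GF=O(\jb{\tau-n}^{-1-\delta})$ on $\K$. It follows that
\[
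\chi GF=G_\infty\big(\chi F+[P,\chi]GF\big)=O\big(\jb r^{-\nu}\jb{\tau-n}^{-1-\delta}\big).
\]
By Lemma \ref{lem:pair}, $G$ is summable.

\medskip\noindent\emph{Step 4: summability implies all four statements, for every $R$.}
Statements 1--3 follow from \eqref{summ} and Young's inequality. For statement 4, notice that the time translates of $P$ satisfy (G2) uniformly, with $a$ equal to the original value of $a_0$. Apply Proposition \ref{prop:sharp} to them.

Since statement 4 implies statement 3, the proof is complete.\qed

\section{Proof of Theorem \ref{thm:tail}}\label{sec:tail}

By Section \ref{sec:alt}, $G$ is summable. Thus \eqref{upper} follows from Proposition \ref{prop:sharp}. We return to the notation of the proof of that proposition, with $\beta'=b$ and with $T$ so large that $\theta F=0$. In particular $P_*=\Box$, $\theta=\vartheta(\tau/T)$ and $f=\Box(\chi\ph)$.

\subsection{The radiation field and the free tail}

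For large $r$, in the coordinates $(u,r,\sigma)$, the equation and \eqref{upper} give $\partial_u\partial_r(r^\nu\ph)=O(r^{-2})$. Integrating from $u=0$, and then from $r=\infty$, we find
\begin{equation}\label{rad}
r^\nu\ph=\Phi(u,\sigma)+O(\jb u/r),\qquad\Phi=O(\jb u^{-b}).
\end{equation}

In Case I, (G2) and (G4) imply that the coefficients of $V_1$ are $O(\jb u^{a-a_0})$. By \eqref{rad}, with $\eta\le1$,
\[
f=-r^{-\nu-1-b}\,V_1(u,\sigma;\partial_u,-\nu,\partial_\sigma)\Phi+O\big(\jb\tau^{N'}r^{-\nu-1-b-\eta}\big)
\]
for some $N'$. The integrand defining $A$ is $O(\jb u^{-1-a_0})$, so $A$ is well defined.

In Case II, the bound on $f_n$ preceding \eqref{early} gives $\int|f_n|\lesssim\jb n^{-1-3a_0/4}$, so $q$ is well defined.

In both cases $\T=\sum_n\T_n$, where $\T_n$ is obtained by inserting the $n$-th function of the partition of unity in the integral for $A$ or $q$. Consider the region $T\le\tau\le5T$. For $n<T/2$, Proposition \ref{prop:flat}, translated in time by $n$, gives
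\[
|G_0f_n-\T_n|\lesssim\jb n^{N''}T^{-\nu-b-\delta}m_T
\]
for some $N''$. Here the error caused by translating $\T_n$ is $\lesssim\jb nT^{-\nu-b-1}m_T$.

We use this estimate for $n\le T^\kappa$, where $\kappa(N''+1)=\delta/2$. For $n>T^\kappa$ we estimate the two terms separately. By \eqref{early} and \eqref{ang}, each is $\lesssim\jb n^{-1-3a_0/4}T^{-\nu-b}m_T$.

Summing over $n$ in \eqref{zsplit}, and interpolating to recover the derivatives, we obtain
\[
z=-\theta\T+O(T^{-\nu-b-\delta}m_T).
\]
Then \eqref{cut} and \eqref{summT} yield
\begin{equation}\label{almost}
\ph=\tchi\T-G\big(E(\theta\T)\big)+O(T^{-\nu-b-\delta}m_T)\qquad\text{for }2T\le\tau\le4T .
\end{equation}

\subsection{The profile}

Notice that $E1=P\tchi=O(\jb r^{-2-a_0})$. Define
\[
\zeta=\tchi-G\big(\vartheta(\tau)E1\big).
\]
Then $P\zeta=0$ for $\tau\ge2$, and $\zeta-\tchi=O(\jb r^{-a_0/2})$ by summability.

Let $p\in\M$ be a point with $\tau(p)=3T$. In view of \eqref{almost}, we must show that
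\begin{equation}\label{goal}
\big|G(E(\theta\T))-(\tchi-\zeta)\T\big|\lesssim T^{-\nu-b-\delta}m_T\qquad\text{at }p .
\end{equation}
If $r(p)\ge T^{1/2}$, each of the two terms satisfies this bound, by \eqref{summT} and the estimate for $\zeta-\tchi$.

If $r(p)\le T^{1/2}$, the left hand side of \eqref{goal} equals $|GH(p)|$, where
\[
H=E(\theta\T)-\T(p)\,\vartheta(\tau)E1 .
\]
The function $\T$ is smooth and homogeneous of degree $-\nu-b$ inside the light cone, and $\theta$ varies on the scale $T$. For $\tau\le5T$, therefore,
\[
H=O\Big(T^{-\nu-b}\jb r^{-2-a_0}\min\Big\{1,\frac{|\tau-3T|+r+T^{1/2}}T\Big\}\Big).
\]
For $0<\kappa\le a_0/2$, this implies
\[
H=O\big(T^{-\nu-b-\kappa/2}\jb{\tau-3T}^\kappa\jb r^{-2-a_0/2}\big).
\]
Apply \eqref{summ} with $(c,c')=(a_0/2,0)$, and take $\kappa$ smaller than the corresponding $\delta$. This proves \eqref{goal}.

Thus $|\ph-\zeta\T|\lesssim w_{b+\delta}$. Since both terms are $O(w_b)$, interpolation gives \eqref{asym}.

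Finally, suppose that $P1=0$ and that there is no Dirichlet boundary. Then $\vartheta(\tau)(1-\tchi)$ is $G$ of its image under $P$. For $\tau\ge2$ this gives
\[
\zeta=1-G\big([P,\vartheta(\tau)](1-\tchi)\big)=1+O(w_b).
\]
So $\zeta$ may be replaced by $1$.

\subsection{Non-vanishing of the tail in Case II}

Continuity of $F\mapsto q$ follows from the estimates above. Take $F_1$ supported in $\{1<r<2,\ 4<t<5\}$ with $\int F_1=1$. For large $\rho$, let
\[
F_\rho=\rho^{-d-1}F_1(t/\rho,x/\rho).
\]
By \eqref{flat} and scaling, $G_0F_\rho=O(w_\nu)$ uniformly in $\rho$. By \eqref{res} and Proposition \ref{prop:sharp}, the same holds for $\ph=GF_\rho$.

This solution is supported in $\{\tau\ge\rho\}$, and $\Box(\chi\ph)=F_\rho+O(\omega_aw_\nu)$. In Case II the weight $\omega_aw_\nu$ is integrable over $\{\tau\ge0\}$. Hence $q\to1$ as $\rho\to\infty$.\qed

\section{Proofs of the applications}\label{sec:app}

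\subsection{Proof of Corollary \ref{cor:bondi}}

On the end,
\[
r^2(P-\Box)=\partial_r\,r^2(Y-1)\partial_r-\partial_r\,r^2U^A\partial_A-\nabla_A\,r^2U^A\partial_r+\nabla_A\,(e^{2\lambda}h^{AB}-\gamma^{AB})\partial_B .
\]
Hence (G2) and (G4) hold with $a=1$, and $b=2$. Put $W^A=-\frac12\nabla_BC^{AB}$. From \eqref{bondi},
\[
V_1(u,\sigma;\partial_u,-1,\partial_\sigma)\Phi=-2M\Phi+W^A\nabla_A\Phi+\nabla_A(W^A\Phi)-\nabla_A(C^{AB}\nabla_B\Phi).
\]
Multiply by $y(\sigma)=t-x\cdot\sigma$ and integrate by parts on the sphere. The result is
\[
\int_{\Sp^2}\Phi\Big(-2My-y\nabla_AW^A-(2W^A+\nabla_BC^{AB})\nabla_Ay-C^{AB}\nabla_A\nabla_By\Big)d\sigma .
\]
The third term vanishes by the definition of $W$. The fourth vanishes because $C$ is trace-free and the Hessian of $y$ is pure trace. What remains is $-2\int\mathfrak m\Phi y\,d\sigma$. Since $c_2=1$, formula \eqref{TI} becomes \eqref{price}.

For the last assertion, choose $k\in C_c^\infty((2,\infty))$ with $\iint\mathfrak m\,k(u)\,d\sigma du\ne0$. For large $\rho$, let
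\[
\psi_\rho=\vartheta(r/\rho)\,k(u)/r,\qquad F_\rho=\Box\psi_\rho .
\]
Then $F_\rho$ is compactly supported, and $GF_\rho=\psi_\rho-G\big((P-\Box)\psi_\rho\big)$.

Let $a'=1-a_0/2$. The function $(P-\Box)\psi_\rho$ is $O(r^{-4})$, and is supported where $r\ge\rho$ and $u$ is bounded. It is therefore $O(\rho^{-a_0/2}\omega_{a'}w_{1+a'})$. By Proposition \ref{prop:sharp} with $a'$ in place of $a$, the radiation field of $GF_\rho$ is
\[
k(u)+O\big(\rho^{-a_0/2}\jb u^{-2+a_0/2}\big).
\]
Since $\mathfrak m=O(\jb u^{1-a_0})$, we conclude that $\iint\mathfrak m\Phi\to\iint\mathfrak mk\ne0$ as $\rho\to\infty$. The continuous linear functional $F\mapsto\iint\mathfrak m\Phi$ is thus non-zero.\qed

\subsection{Proof of Corollary \ref{cor:nl}}

Let $y(T)=\sup_{\tau\ge T}\jb r^\nu|\ph|$. The nonlinear term is $O(\jb r^{-\nu-2-a})$ everywhere. By interpolation, it is $O(y(T)^{3/2}\jb r^{-\nu-2-a})$ for $\tau\ge T$. Summability gives
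\[
y(2T)\le CT^{-\delta}+Cy(T)^{3/2}.
\]
Since $y(T)\to0$, the last term is at most $\frac14y(T)$ for large $T$. It follows that $y(T)\lesssim T^{-\delta}$, and so $\jb r^\nu\ph=O(\jb\tau^{-\delta/2})$.

Now suppose that $\ph=O(w_\beta)$, which is true for $\beta=-\nu$. Since $\jb r^{-2-a}\lesssim\omega_a$, the nonlinear term is $O(\omega_aw_{\beta+\delta/2})$. Proposition \ref{prop:sharp} improves $\beta$ to $\min(\beta+\delta/2,b)$. After finitely many steps, $\beta=b$.\qed

\end{document}
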